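\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\px}{\partial_x}
\newcommand{\pv}{\partial_\vartheta}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\fp}{\mathrm{f.p.}\!\!\int}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Solitary waves for the 1D pure power NLS]{Full asymptotic stability of solitary waves for the 1D focusing pure power Schr\"odinger equation}
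\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the full asymptotic stability of the solitary waves of the focusing pure power Schr\"odinger equation on the line for all exponents $3<p<5$ outside a discrete set. Small perturbations in a weighted Sobolev space decay uniformly and scatter to free waves, and the frequency and velocity of the solitary wave converge. No symmetry is needed for $p\le3+\sqrt3$, while for larger $p$ we treat even perturbations. These equations are not integrable, and they have an internal mode that radiates only at a harmonic whose order grows with $p$. We make no spectral hypotheses. The Fermi golden rule is established at every order by an induction that starts from the breaking of the null structure of the cubic equation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The pure power Schr\"odinger equation on the line}

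The subject of this paper is the equation
\begin{equation}\label{NLS}
i\partial_t\psi+\px^2\psi+|\psi|^{p-1}\psi=0,\qquad (t,x)\in\R\times\R,\quad 3<p<5.
\end{equation}
It is globally well-posed in $H^1\cap L^{2,1}$, where $\|f\|_{L^{2,s}}=\|\jap x^sf\|_{L^2}$. Its solitary waves are obtained by phase shifts, translations and Galilei boosts from $e^{i\omega t}Q_\omega$, where
\[
Q_\omega(x)=\omega^{\frac1{p-1}}Q(\sqrt\omega x),\qquad Q(x)^{p-1}=\tfrac{p+1}2\sech^2\bigl(\tfrac{p-1}2x\bigr).
\]

Pure power solitary waves are orbitally stable exactly when $p<5$, see \cite{CL,W86}. Small localized solutions scatter to free waves exactly when $p>3$, see \cite{Barab,CW}. Hence $3<p<5$ is the range in which a perturbed solitary wave can be expected to resolve into a solitary wave and a free wave.

There are two obstacles. First, the linearized operator has an \emph{internal mode}, that is, an eigenvalue $\lambda=\lambda(p)\in(0,1)$. The corresponding oscillation can only be damped nonlinearly, through the harmonic of order
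\[
N=N(p):=\min\{n\in\mathbb N:n\lambda>1\},
\]
and this requires a coupling coefficient not to vanish (the Fermi golden rule). Second, the equation is mass-subcritical and has arbitrarily small solitons. Thus the slowly decaying radiation emitted by the internal mode need not disperse merely because it is small in $H^1$.

\subsection{Main result}

We will see in Proposition~\ref{prop:spec} that $\lambda^2>1-\frac14(p-3)^2$. In particular,
\[
N(p)=2\quad\text{for}\quad 3<p\le3+\sqrt3\approx4.73 .
\]
By the symmetries of \eqref{NLS} it suffices to perturb $e^{it}Q$.

\begin{theorem}\label{thm}
There is a set $\mathcal E\subset(3,5)$ with no accumulation point in $[3,5)$ such that for every $p\in(3,5)\setminus\mathcal E$ and every $0<s<\frac1{2N-2}$ there are constants $\eps_0,\theta,C>0$ with the following property. Let
\[
\eps:=\|u_0\|_{H^1}+\|u_0\|_{L^{2,1}}\le\eps_0,
\]
and if $N\ge3$ assume that $u_0$ is even. Then the solution to \eqref{NLS} with $\psi(0)=Q+u_0$ can be written as
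\[
\psi(t,x)=e^{i\gamma(t)}e^{iv(t)(x-X(t))}Q_{\omega(t)}(x-X(t))+r(t,x),\qquad t\ge0,
\]
with $C^1$ paths $\gamma,v,X,\omega$. There are $\omega_\infty>0$ and $v_\infty\in\R$ such that
\begin{align*}
|\omega(t)-\omega_\infty|+|v(t)-v_\infty|&\le C\eps^\theta\jap t^{-2s},\\
\|r(t)\|_{L^\infty}&\le C\eps^\theta
\begin{cases}\jap t^{-s}&\text{if }N=2,\\ \jap t^{-s/2}&\text{if }N\ge3.\end{cases}
\end{align*}
Moreover, there is $u_+\in H^1$ such that
\[
\lim_{t\to\infty}\bigl\|r(t)-e^{it\px^2}u_+\bigr\|_{L^2}=0 .
\]
\end{theorem}

\begin{remark}
For $N=2$ the decay rate is that of free waves up to an arbitrarily small loss. Since $\mathcal E$ does not accumulate at $3$, the theorem covers arbitrary small perturbations for every $p$ slightly larger than $3$.
\end{remark}

\begin{remark}
The theorem has two limitations. The set $\mathcal E$ consists of the exponents for which $1/\lambda$ is an integer and of the zeros of the Fermi golden rule coefficient. We do not locate these zeros, so we do not decide whether a given exponent such as $p=4$ is exceptional. For $N\ge3$ we impose evenness, because the damping is then too slow for our estimates to control the drift of the center.
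\end{remark}

\subsection{References}

One distinguishes \emph{local} asymptotic stability, which is convergence on bounded sets around the solitary wave, from \emph{full} asymptotic stability, which describes the solution on the whole line and includes decay rates.

The damping of internal modes by radiation goes back to \cite{Sigal,BP,SW}; for higher harmonics see \cite{GS}. On the line, full asymptotic stability in the presence of an internal mode was proved in \cite{BP,BS}. These works require nonlinearities that vanish to high order at the origin, and they assume the Fermi golden rule. Collot and Germain \cite{CG} allow cubic terms, but exclude internal modes and threshold resonances. Local asymptotic stability with an internal mode was obtained by Martel \cite{Martel} and Rialland \cite{Rialland} for near-cubic equations; see \cite{CLY} for moving kinks.

\smallskip
\noindent\emph{Closely related articles.}
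For pure powers, detailed asymptotics were known on either side of our range. Krieger and Schlag \cite{KS} constructed stable manifolds for $p>5$. For $p=3$ one can use inverse scattering \cite{CP}. Li and L\"uhrmann \cite{LL} gave a perturbative proof for $p=3$ based on quadratic null structures, and pointed to non-integrable models with internal modes or resonances as the next problem. Their paper is our starting point.

Inside the range $3<p<5$, the closest result is due to Cuccagna and Maeda \cite{CM}. Building on \cite{ColesG}, they proved local asymptotic stability under even perturbations for $0<|p-3|\ll1$. Their expansion of the golden rule coefficient corresponds to the case $m_1=m_2=1$ of Lemma~\ref{lem:expand} below. Internal mode damping together with scattering was recently established for a one-dimensional Klein--Gordon model with a quartic term by Chen, Diebou, Kairzhan and Pusateri \cite{CDKP}. We are not aware of an earlier full asymptotic stability result for any exponent $3<p<5$.

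\subsection{Overview of the proof}
\mbox{}

\smallskip
\noindent\emph{Linearized Operator.}
The factorization of \cite{CGNT} reduces the eigenvalue problem to a symmetric system with an attractive potential. From it we read off that there is exactly one internal mode and no threshold resonance, that $\lambda(p)$ decreases, and the lower bound for $\lambda$.

\smallskip
\noindent\emph{Fermi Golden Rule.}
The coefficient $\Gamma_{j+1}(p)$ of order $j+1$ has a square root branch point where $j\lambda(p)=1$. The difference of its two branches is nonzero as soon as $\Gamma_j$ and a certain three-wave interaction coefficient are nonzero. In Lagrangian coordinates we compute all three-wave coefficients to first order in $p-3$, and none of them vanishes. By induction, no $\Gamma_j$ vanishes identically.

\smallskip
\noindent\emph{Dispersion of the Radiation.}
The golden rule makes the amplitude $z$ of the internal mode decay like $t^{-1/(2N-2)}$. We show that the profile of the emitted radiation is then small in $L^{2,s}$ for $s<\frac1{2N-2}$. The scale invariant weight for \eqref{NLS} is $s_c=\frac2{p-1}-\frac12$, and the lower bound for $\lambda$ gives
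\begin{equation}\label{window}
s_c<\frac\lambda2\le\frac1{2N-2}\qquad\text{for all }3<p<5 .
\end{equation}
So the damping is always fast enough for the radiation to scatter.

\section{Preliminaries}

\noindent\emph{Notation.}
Implicit constants may depend on $p$ and $s$. We set
\[
\nu=\tfrac{p-1}2\in(1,2),\quad q=\sech^2(\nu x),\quad W=Q^{p-1}=(\nu+1)q,\quad F(u)=|u|^{p-1}u .
\]
Then $Q'=-\tanh(\nu x)Q$, and $F$ is a $C^3$ map of $\R^2$. We write $\jap{f,g}=\operatorname{Re}\int f\bar g$ and $\vec f=(f,\bar f)$. The dot product on $\mathbb C^2$ is bilinear, and $\sigma_1,\sigma_3$ are the Pauli matrices. The mass and the energy are $\mathsf M=\frac12\int|\psi|^2$ and $\mathsf E=\int\frac12|\psi_x|^2-\frac1{p+1}|\psi|^{p+1}$.

\smallskip
\noindent\emph{Weighted norms.}
For $0<s<1$ we use the Galilei invariant norms of \cite{GOV},
\[
\|u\|_{s,t}:=\|e^{-it\px^2}u\|_{L^{2,s}}\sim\|u\|_{L^2}+t^s\|e^{-ix^2/4t}u\|_{\dot H^s}\qquad(t>0).
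\]
Gauge invariance and the description of $\dot H^s$ by differences give
\begin{equation}\label{chain}
\|F(u)\|_{s,t}\lesssim\|u\|_{L^\infty}^{p-1}\|u\|_{s,t}.
\end{equation}

\begin{lemma}\label{lem:sob}
(i) Let $0<r'\le r<1$, $r\ne\frac12$, and $0<r+\frac12-2r'<1$. Let $\phi\in H^r$, with $\phi(0)=0$ if $r>\frac12$. Then
$\|1_{\tau>0}\jap{\sqrt\tau}^{-1}\phi(\sqrt\tau)\|_{H^{r'}}\lesssim\|\phi\|_{H^r}$.

(ii) If $0<s<\frac12$, then $\|\xi\jap\xi^{-1}\phi(\xi^2)\|_{H^s}\lesssim\|\phi\|_{H^s}$.
\end{lemma}

\begin{proof}
The $L^2$ bounds follow by changing variables. By Hardy's inequality, the dyadic piece of $\phi$ at distance $K$ from the origin, rescaled to unit distance, has $H^r$ norm $\lesssim K^{r-1/2}\|\phi\|_{H^r}$. At unit distance, squaring is a diffeomorphism. Scaling back, the piece $\sqrt\tau\sim K$ in (i) has $\dot H^{r'}$ norm $\lesssim K^{r+1/2-2r'}\jap K^{-1}\|\phi\|_{H^r}$. The piece $|\xi|\sim K$ in (ii) has $\dot H^s$ norm $\lesssim K^{s-1/2}\min(1,K)\|\phi\|_{H^s}$. Both bounds are summable over $K\in2^{\mathbb Z}$.
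\end{proof}

\section{Spectral Theory}

Let $L_-=-\px^2+1-W$ and $L_+=-\px^2+1-pW$, and put
\[
\cM(\mu)=-\px^2+1-W\begin{bmatrix}\nu+1&\nu\\ \nu&\nu+1\end{bmatrix}-\mu\sigma_3,\qquad\cH=\sigma_3\cM(0).
\]
The linearized equation is $i\partial_t\vec\eta=\cH\vec\eta$. For $E=(E^1,E^2)$, the equation $\cM(\mu)E=0$ reads
\begin{equation}\label{ab}
L_+a=\mu b,\qquad L_-b=\mu a,\qquad a=E^1+E^2,\quad b=E^1-E^2 .
\end{equation}
We recall the following facts for $p<5$ from \cite{W85,CGNT}. The spectrum of $\cH$ is real and symmetric about $0$, and its essential part is $\{|\mu|\ge1\}$. The generalized kernel is four-dimensional and is generated by the symmetries. Moreover, $L_-\ge0$, and the kernels of $L_-$ and $L_+$ are spanned by $Q$ and $Q'$.

\subsection{Generalized eigenfunctions}

In this subsection $p$ may also be close or equal to $3$. Let $\mu>0$ and $\kappa=\sqrt{1-\mu}$. We use the standard asymptotic theory of systems with exponentially decaying coefficients, see e.g.\ \cite[Section 5]{KS}. As $x\to+\infty$, a basis of solutions of $\cM(\mu)E=0$ behaves like $(0,e^{\pm\sqrt{1+\mu}\,x})$ and $(e^{\pm\kappa x},0)$, where $e^{\pm\kappa x}$ is replaced by $1,x$ if $\kappa=0$. The fastest decaying solution $D_\mu\sim(0,e^{-\sqrt{1+\mu}\,x})$ solves a Volterra equation and is analytic in $(\mu,p)$.

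The following positivity argument is in the spirit of \cite{CGP}, where embedded eigenvalues are excluded for general one-dimensional ground states.

\begin{lemma}\label{lem:pos}
We have $D_\mu(0)\neq0$ and $D_\mu'(0)\ne0$.
\end{lemma}

\begin{proof}
Let $a,b$ correspond to $D_\mu$. For large $x$ we have $a>0>b$, and $a/Q'$ and $b/Q$ tend to $0$. By \eqref{ab}, for $x>0$,
\[
Q^2\Bigl(\frac bQ\Bigr)'=\mu\int_x^\infty Qa,\qquad (Q')^2\Bigl(\frac a{|Q'|}\Bigr)'=\mu\int_x^\infty|Q'|b .
\]
As long as $a>0>b$, both $-b/Q$ and $a/|Q'|$ therefore increase when $x$ decreases. Hence $a>0>b$ on $(0,\infty)$, and $b(0)<0<b'(0)$.
\end{proof}

We let $E_\mu$ be the even solution whose value at $0$ is $D_\mu'(0)$ rotated by a right angle. It is real, nonzero, and analytic in $(\mu,p)$. Up to a factor it is the only even solution whose Wronskian with $D_\mu$ vanishes, that is, which does not contain the mode $e^{+\sqrt{1+\mu}\,x}$. Thus
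\begin{equation}\label{Egrowth}
E_\mu=O\bigl(e^{(|\operatorname{Re}\kappa|+\epsilon)|x|}\bigr)\qquad\text{for every }\epsilon>0,
\end{equation}
locally uniformly for $(\mu,p)$ in a complex neighborhood of the real parameters.

\subsection{The internal mode}

Let $S=Q\px Q^{-1}$ and
\[
L_2=-\px^2+1+(\nu-1)q,\qquad L_3=-\px^2+1-(\nu-1)(2\nu-1)q .
\]
By \cite[Section 3]{CGNT} we have $L_-=S^*S$, $L_2=SS^*$ and $SL_+S^*=S^*L_3S$. If $(a,b)$ solves \eqref{ab}, then $w=S^2b/\mu$ and $w_*=L_3w/\mu$ satisfy $Sb=S^*w_*$, and so
\begin{equation}\label{ww}
L_3w=\mu w_*,\qquad L_2w_*=\mu w .
\end{equation}
This correspondence between solutions is bijective, with inverse $a=(S^*)^2w_*/\mu$, $b=L_+a/\mu$. With $w=f+g$ and $w_*=f-g$, the system \eqref{ww} becomes
\begin{equation}\label{fg}
\begin{aligned}
(-\px^2+1-\mu)f-(\nu-1)^2qf-\nu(\nu-1)qg&=0,\\
(-\px^2+1+\mu)g-(\nu-1)^2qg-\nu(\nu-1)qf&=0 .
\end{aligned}
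\end{equation}

\begin{proposition}\label{prop:spec}
Let $3<p<5$. The only nonzero eigenvalues of $\cH$ are $\pm\lambda$ with $0<\lambda<1$. They are simple, $E_\lambda$ is an eigenfunction, and $\int\sigma_3E_\lambda\cdot E_\lambda>0$. The equations $\cM(\pm1)E=0$ have no nonzero bounded solution. The function $\lambda(p)$ is analytic, $\lambda'<0$, and
\begin{equation}\label{lower}
\lambda^2>\nu(2-\nu)=1-(\nu-1)^2 .
\end{equation}
\end{proposition}

\begin{proof}
An eigenfunction with eigenvalue $\mu\ge1$ is a multiple of $D_\mu$, and so is its reflection. Then $D_\mu$ is even or odd, contrary to Lemma~\ref{lem:pos}.

For $0\le\mu\le1$, let $\mathfrak q_\mu$ be the quadratic form of the symmetric operator in \eqref{fg}, and let $e(\mu)$ be the bottom of its spectrum. The ground state of $L_3$ is $Q^{\nu-1}$, with eigenvalue $\nu(2-\nu)$, so $e(0)>0$. Taking $g=0$ and for $f$ a wide bump shows $e(1)<0$. Since $e$ is concave, it has a unique zero $\lambda\in(0,1)$. By the Perron--Frobenius theorem, the null space at $\mu=\lambda$ is spanned by an even pair with $f,g>0$. Concavity gives $e'(\lambda)<0$, so $\lambda$ is analytic in $p$. The corresponding eigenfunction of $\cH$ is a multiple of $E_\lambda$. We have $\int\sigma_3E_\lambda\cdot E_\lambda=\int ab=\lambda^{-1}\jap{L_-b,b}>0$, which also excludes a Jordan block.

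There are no eigenvalues in $(0,\lambda)$, because $e>0$ there. Suppose that \eqref{ww} has a nonzero bounded solution for some $\mu\in(\lambda,1]$. Together with a compactly supported pair on which $\mathfrak q_\mu<0$, it spans a plane on which $\mathfrak q_\mu\le0$. This plane contains a nonzero element with $w(0)=0$. For such $w$ we have $\int(w')^2\ge2\nu^2\int qw^2$, since $\tanh(\nu x)$ solves $-y''=2\nu^2qy$. This gives the contradiction
\[
2\mathfrak q_\mu\ge\int(w')^2-(\nu-1)(2\nu-1)qw^2+(\nu-1)qw_*^2>0 .
\]

In the variable $y=\nu x$, the form $\mathfrak q_\mu/\nu$ has the integrand
\[
f_y^2+g_y^2+\frac{(1-\mu)f^2+(1+\mu)g^2}{\nu^2}-\sech^2(y)\Bigl(\bigl(1-\tfrac1\nu\bigr)^2(f^2+g^2)+2\bigl(1-\tfrac1\nu\bigr)fg\Bigr).
\]
Its $\nu$-derivative is negative when $f,g>0$, so $\lambda'<0$ by first order perturbation theory. Finally, for the eigenfunction,
\[
\lambda^2\|w\|_{L^2}^2>\lambda^2\jap{L_2^{-1}w,w}=\jap{L_3w,w}\ge\nu(2-\nu)\|w\|_{L^2}^2 .\qedhere
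\]
\end{proof}

Since $2s_c=(2-\nu)/\nu<\sqrt{\nu(2-\nu)}$, this proves \eqref{window}. We denote by $P_d$ the Riesz projection of $\cH$ for $\{0,\pm\lambda\}$. It satisfies $P_d^*=\sigma_3P_d\sigma_3$.

\section{Linear Decay Estimates}

Fix $0<s<\frac12$ and a small $c>0$. It is chosen so that $W$, the functions in the range of $P_d$, and the profiles in Section~\ref{sec:setup} are $O(e^{-3c|x|})$. Put
\[
\|f\|_\loc=\|e^{-c|x|}f\|_{L^2},\qquad \mathcal K=L^2(e^{-2c|x|}dx+\delta_0),\qquad\mathcal K^*=L^2(e^{2c|x|}dx)\oplus\mathbb C\delta_0,
\]
\[
\|f\|_{\cY}=\|\jap t^sf\|_{L^2([0,T];\mathcal K)},\qquad\|g\|_{\cY^*}=\|\jap t^sg\|_{L^2([0,T];\mathcal K^*)}.
\]
All estimates are uniform in $T$. The operator $-\px^2$ has a threshold resonance, so we use $H=-\px^2+2\delta_0$ as a reference operator.

\begin{lemma}\label{lem:H}
Let $\frac14\le\frac1\ell<\frac14+\frac s2$. Then
\begin{align}
\|e^{itH}u\|_{L^{2,s}}&\sim\|u\|_{s,t},\label{H1}\\
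\|e^{-itH}f\|_{L^\ell_tL^\infty_x}+\|e^{-itH}f\|_\cY&\lesssim\|f\|_{L^{2,s}},\label{H2}\\
\Bigl\|\int_0^Te^{itH}g(t)\,dt\Bigr\|_{L^{2,s}}&\lesssim\|g\|_{\cY^*}.\label{H3}
\end{align}
\end{lemma}

\begin{proof}
On even functions, $H$ is the Laplacian on $x>0$ with the condition $u'(0)=u(0)$. For even $u$, put $u_>=1_{x>0}u$ and
\[
\widehat{\mathcal Ju}(\xi)=\hat u_>(\xi)+m(\xi)\hat u_>(-\xi),\qquad m(\xi)=\frac{i\xi+1}{i\xi-1}.
\]
Then $\mathcal Ju$ is the unique $L^2$ extension of $u|_{x>0}$ for which $(\px-1)\mathcal Ju$ is odd. Hence $\mathcal Je^{-itH}=e^{it\px^2}\mathcal J$. Reflection, $m(D)$ and multiplication by $1_{x>0}$ are bounded for $\|\cdot\|_{s,t}$ uniformly in $t$, the last because $s<\frac12$. So $\|\mathcal Ju\|_{s,t}\sim\|u\|_{s,t}$, which gives \eqref{H1}.

The $L^\ell_tL^\infty_x$ bound now reduces to the free flow. For data supported in $\jap x\sim K$, use the $L^4_tL^\infty_x$ Strichartz estimate for $|t|\le K^2$ and the dispersive estimate for $|t|\ge K^2$. Both give $K^{2/\ell-1/2}$ times the $L^2$ norm, which is summable against $K^{-s}$.

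Let $e(x,\xi)=e^{ix\xi}+m(-\xi)e^{-ix\xi}$. Since $e(x,0)=0$, the function $\jap\xi e(x,\xi)/\xi$ and its $\xi$-derivative are $O(\jap x^2)$. Up to constants, for $x\ge0$,
\[
e^{-itH}f(x)=\int_0^\infty e^{-it\xi^2}e(x,\xi)\widehat{\mathcal Jf}(\xi)\,d\xi,\qquad\widehat{\mathcal Jg}(\xi)=\int_\R\overline{e(|x|,\xi)}g(x)\,dx .
\]
Take Fourier transforms in $t$ for fixed $x$. Then the $\cY$ bound follows from Lemma~\ref{lem:sob}(i) with $r=r'=s$, and \eqref{H3} follows from Lemma~\ref{lem:sob}(ii). For odd functions $H=-\px^2$, and the same proof applies with $\mathcal J=I$ and $e=\sin(x\xi)$.
\end{proof}

For an operator-valued symbol $R(\tau)$, let $\mathbf R$ be the Fourier multiplier in time that acts on $e^{-i\tau t}$ by $R(\tau)$. Functions on $[0,T]$ are extended by zero. If $R$ is bounded in $C^\beta$ with $\beta>s$, then it multiplies $H^s_\tau$, so $\mathbf R$ is bounded for the weight $\jap t^s$. If $R$ extends to a bounded analytic function on $\operatorname{Im}\tau>0$, then $\mathbf R$ is causal.

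The treatment of the variable phase in the next proposition follows an idea of Beceanu \cite{Bec}.

\begin{proposition}\label{prop:lin}
The resolvent $R(\tau)=(\cH-iP_d-\tau)^{-1}\colon\mathcal K^*\to\mathcal K$ is analytic for $\operatorname{Im}\tau>0$, bounded in $C^{1/2}$ up to the real axis, and smooth there away from $\pm1$. Suppose that $|\dot\gamma-1|\lesssim\eps$ and that $\zeta=e^{i\gamma}\eta_0\in C([0,T];H^1)$ solves
\[
i\partial_t\zeta+\px^2\zeta=f-e^{i\gamma}\bigl(F'(Q)\eta_0+g\bigr).
\]
Then, with $o(1)\to0$ as $\eps\to0$,
\[
\|\vec\eta_0-\mathbf R\sigma_3\vec g\|_\cY\lesssim\|\zeta(0)\|_{L^{2,s}}+\int_0^T\|f\|_{s,t}\,dt+\|P_d\vec\eta_0\|_\cY+o(1)\|g\|_{\cY^*}.
\]
\end{proposition}

\begin{proof}
Let $\cH_0=\sigma_3(H+1)$, $R_0(\tau)=(\cH_0-\tau)^{-1}$, and $B=\cH-iP_d-\cH_0\colon\mathcal K\to\mathcal K^*$. The kernel of $(H-k^2)^{-1}$ is
\[
\frac i{2k}\Bigl(e^{ik|x-y|}-\frac{e^{ik(|x|+|y|)}}{1-ik}\Bigr),\qquad\operatorname{Im}k\ge0 .
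\]
It is smooth at $k=0$, where it is bounded in $x$. Thus $R_0(\tau)\colon\mathcal K^*\to\mathcal K$ is compact, of class $C^{1/2}$ on $\operatorname{Im}\tau\ge0$, smooth away from $\pm1$, and tends to zero at infinity.

We claim that $1+R_0(\tau)B$ is injective for $\operatorname{Im}\tau\ge0$. A null vector $E$ solves $(\cH-iP_d-\tau)E=0$. Applying $P_d$ gives $P_dE=0$, so $\cM(\tau)E=0$. Off the essential spectrum $E$ decays, hence $E=P_dE=0$. For $\tau=\pm1$, $E$ is bounded and vanishes by Proposition~\ref{prop:spec}. For real $|\tau|>1$, $E$ is outgoing at both ends. Since $\operatorname{Im}(\bar E\cdot E')$ is constant, both outgoing amplitudes vanish, and again $E=0$. This proves the claim. By the Fredholm alternative, $(1+R_0B)^{-1}$ and $R=(1+R_0B)^{-1}R_0$ have the asserted properties.

Duhamel's formula for $H$ gives
\[
\vec\eta_0=\vec\eta_1-\mathbf R_0^\gamma\bigl(B\vec\eta_0+iP_d\vec\eta_0-\sigma_3\vec g\bigr),\qquad\mathbf R_0^\gamma=e^{-i(\gamma-t)\sigma_3}\mathbf R_0e^{i(\gamma-t)\sigma_3}.
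\]
Here $\|\eta_1\|_\cY\lesssim\|\zeta(0)\|_{L^{2,s}}+\int_0^T\|f\|_{s,t}dt$ by \eqref{H1}, \eqref{H2} and Minkowski's inequality. Next, $\mathbf R_0^\gamma-\mathbf R_0=o(1)$ as an operator $\cY^*\to\cY$. To see this, approximate $R_0$ in $C^\beta$, $s<\beta<\frac12$, by a diagonal $C_c^\infty$ symbol. The kernel of the latter is Schwartz in $t-t'$, and the conjugation multiplies it by $1+O(\eps|t-t'|)$. It remains to apply the causal operator $(1+\mathbf R_0B)^{-1}$ and to absorb $o(1)\|\eta_0\|_\cY$.
\end{proof}

\section{Setting up the Analysis}\label{sec:setup}

\subsection{The refined profile}

Let $\mathbf F(f,g)=(f^{\nu+1}g^\nu,f^\nu g^{\nu+1})$, expanded in Taylor series at $(Q,Q)$, and let $\mathbf F''$ be its second derivative there. Starting from $\Psi_1=E_\lambda$, define for $j\ge2$
\begin{equation}\label{harm}
G_j=\text{coefficient of }z^j\text{ in }\mathbf F\Bigl((Q,Q)+\sum_{n<j}z^n\Psi_n\Bigr),\qquad\Psi_j=\cM(j\lambda)^{-1}G_j .
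\end{equation}
Here $\Psi_j$ is defined if $j\lambda<1$, and $G_j$ if $(j-1)\lambda<1$. The Green's function of $\cM(j\lambda)$ decays at the rate $\sqrt{1-j\lambda}>1-j\lambda$. By induction, $\Psi_j=O(Qe^{j\lambda|x|})$ and $G_j=O(Q^pe^{j\lambda|x|})=O(e^{-|x|})$. The Fermi golden rule coefficient of order $j$ is
\[
\Gamma_j(p)=\int G_j\cdot E_{j\lambda}\,dx .
\]
By \eqref{Egrowth} it is analytic on the interval where $(j-1)\lambda(p)<1$.

In the rest of this section we assume $(N-1)\lambda<1<N\lambda$. We use a refined profile in the sense of \cite{CM21}.

\begin{lemma}\label{lem:profile}
There are real, even, smooth, exponentially decaying functions $\Phi_{jk}$ with $(\Phi_{10},\Phi_{01})=E_\lambda$, and a real polynomial $\Lambda=\lambda+O(|z|^2)$ in $|z|^2$, such that
\[
\Phi=Q+\sum_{1\le j+k\le N}z^j\bar z^k\Phi_{jk},\qquad\cR=\Phi''-\Phi+F(\Phi)+\Lambda(z\partial_z-\bar z\partial_{\bar z})\Phi
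\]
satisfy
\begin{equation}\label{res}
\vec\cR=z^NG+\bar z^N\sigma_1G+O(|z|^{N+1}e^{-3c|x|}).
\end{equation}
The error bound persists after applying one of $\px$, $z\partial_z$, $\bar z\partial_{\bar z}$. The function $G$ is real, even and exponentially decaying, $P_d\sigma_3G=0$, and $\int G\cdot E_{N\lambda}=\Gamma_N$.
\end{lemma}

\begin{proof}
We proceed by induction on $j+k$, with $j\ge k$. The coefficient of $z^j\bar z^k$ in $\vec\cR$ is $-\cM((j-k)\lambda)(\Phi_{jk},\Phi_{kj})$ plus terms built from lower orders. We can make it vanish in the following three cases.
\begin{itemize}
\item If $2\le j-k<N$, then $\cM((j-k)\lambda)$ is invertible.
\item If $j=k$, we invert $L_+$ on even functions.
\item If $j-k=1$ and $k\ge1$, the coefficient of $|z|^{2k}$ in $\Lambda$ contributes a free multiple of $\sigma_3E_\lambda$. We use it to meet the solvability condition.
\end{itemize}
This gives $(\Phi_{j0},\Phi_{0j})=\Psi_j$ for $j<N$. In the remaining case we choose $(\Phi_{N0},\Phi_{0N})$ in the range of $P_d$ so that $G=G_N-\cM(N\lambda)(\Phi_{N0},\Phi_{0N})$ satisfies $P_d\sigma_3G=0$. As above, each $\Phi_{jk}$ and its derivatives decay exponentially and are $O(Qe^{(j+k)\lambda|x|})$.

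It remains to bound the Taylor remainder of $F(\Phi)$. Let $\varsigma=|z|e^{\lambda|x|}$. Where $\varsigma\ll1$, the remainder is $O(Q^p\varsigma^{N+1})$, which suffices because $(N+1)\lambda<3<p$. Where $\varsigma\gtrsim1$, every term of the Taylor polynomial obeys the same bound. In that region also $|\Phi|\lesssim|z|^{N-1}e^{-3c|x|}$, and $p(N-1)\ge N+1$. The derivatives are estimated in the same way.
\end{proof}

From now on $\Phi=\Phi(\omega,z)$ denotes the profile rescaled like $Q_\omega$. We set $\pv=-i\omega\Lambda(z\partial_z-\bar z\partial_{\bar z})$ and $Z=\pv\Phi$. The rescaled residual $\cR$ then satisfies
\begin{equation}\label{prof}
i\bigl(\Phi''-\omega\Phi+F(\Phi)\bigr)=Z+i\cR .
\end{equation}

\subsection{Modulation}

Let $\Omega(f,g)=\jap{if,g}$ and
\[
(e_1,\dots,e_6)=(i\Phi,\ \partial_\omega\Phi,\ \partial_{\operatorname{Re}z}\Phi,\ \partial_{\operatorname{Im}z}\Phi,\ iy\Phi,\ \partial_y\Phi).
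\]
At $(\omega,z)=(1,0)$ the vectors $\vec e_n$ span the range of $P_d$, and the matrix $\Omega(e_m,e_n)$ is invertible. By \cite{W86}, $\psi(t)$ stays within $O(\eps)$ in $H^1$ of the phase shifts and translates of $Q$. The implicit function theorem thus gives $C^1$ parameters such that, for all $t\ge0$,
\[
\psi(t,x)=e^{i\gamma}e^{ivy}\bigl(\Phi(\omega,z)+\eta\bigr)(y),\qquad y=x-X,\qquad\Omega(e_n,\eta)=0,
\]
\begin{equation}\label{orb}
\|\eta\|_{H^1}+|z|+|\omega-1|+|v|\lesssim\eps .
\end{equation}
Also $|\gamma(0)|+|X(0)|\lesssim\eps$, and $v=X=0$ for even data. We put
\[
h=|z|^N+\|\eta\|_\loc,\qquad u(t,x)=e^{i\gamma}e^{ivy}\eta(t,y),
\]
and we define $\mathfrak m\in\R^6$ by
\[
\mathfrak m=\bigl(\dot\gamma-v\dot X+v^2-\omega,\ \ \dot\omega,\ \ \dot z+i\omega\Lambda z,\ \ \dot v,\ \ 2v-\dot X\bigr).
\]
Let $Y=\sum\mathfrak m_ne_n$ and $\cL=i(\partial_y^2-\omega+F'(\Phi))$. By \eqref{prof}, equation \eqref{NLS} becomes
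\begin{equation}\label{eta}
\partial_t\eta+(i\mathfrak m_1+i\mathfrak m_5y+\mathfrak m_6\partial_y)\eta+Y=i\cR+\cL\eta+O(|\eta|^2).
\end{equation}
In terms of $u$ it reads
\begin{equation}\label{ueq}
\begin{aligned}
i\partial_tu+\px^2u&=-F(u)+e^{i\gamma}\cG(t,x-X),\\
\cG&=-e^{ivy}\bigl(F(\Phi+\eta)-F(\Phi)-F(\eta)+\cR+iY\bigr).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:mod}
We have
\begin{equation}\label{mod}
|\mathfrak m|\lesssim\eps h,\qquad|\dot v|+|\dot X-2v|+\Bigl|\frac d{dt}\mathsf M(\Phi)\Bigr|\lesssim h^2,\qquad\|\cG\|_{\mathcal K^*}\lesssim h .
\end{equation}
Moreover, there is a function $\mathsf D(\omega,z)\sim|z|^2$ such that
\begin{equation}\label{Ddot}
\frac d{dt}\mathsf D=\jap{\pv\cR,\eta}+O(\eps h^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $e$ be one of the $e_n$ or $Z$, so that $\Omega(e,\eta)=0$. Differentiating this relation and using \eqref{eta} gives
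\begin{equation}\label{pair}
\Omega(e,Y)=\jap{e,\cR}+\Omega(\pv e-\cL e,\eta)+O(|\mathfrak m|h+h^2).
\end{equation}
For $e=Z$ the term $h^2$ carries an extra factor $|z|$.

At $z=0$ the span of the $e_n$ is invariant under $\cL$, so the second term on the right is $O(|z|h)$. Since $P_d\sigma_3G=0$, the first is $O(|z|^{N+1})$. Hence $|\mathfrak m|\lesssim\eps h$. Next, \eqref{prof} gives
\[
\cL e_5=\pv e_5-y\cR-2e_6,\qquad\cL e_6=\pv e_6+i\cR',\qquad\cL Z=\pv Z+i\pv\cR .
\]
As $e_5,e_6$ are odd while $e_1,\dots,e_4,\cR$ are even, \eqref{pair} yields $|\mathfrak m_5|+|\mathfrak m_6|\lesssim h^2$. The bound for $\cG$ follows from its definition. Since $\mathsf M(\psi)=\mathsf M(\Phi)+\mathsf M(u)$ is conserved, \eqref{ueq} then gives the bound for $\mathsf M(\Phi)$.

Let $\mathsf e(M)$ be the energy of the ground state of mass $M$, so that $\mathsf e'(\mathsf M(Q_\omega))=-\omega$. Set $\mathsf D=\mathsf E(\Phi)-\mathsf e(\mathsf M(\Phi))$. We have $\mathsf M(\Phi)=\mathsf M(Q_\omega)+O(|z|^2)$, because $\int Qa=0$ for the internal mode. For $\omega=1$, Taylor expansion gives $\mathsf D=\frac\lambda2|z|^2\int ab+O(|z|^3)$. So $\mathsf D\sim|z|^2$ by scaling. The gradient of $\mathsf E+\omega\mathsf M$ at $\Phi$ is $iZ-\cR$, and it annihilates $e_1,e_5,e_6$. Therefore
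\[
\frac d{dt}\mathsf D=\jap{iZ-\cR,Z+Y}+O(|z|^2h^2)=\Omega(Z,Y)-\jap{Z,\cR}+O(\eps h^2).
\]
Now \eqref{Ddot} follows from \eqref{pair} with $e=Z$.
\end{proof}

\section{The Fermi Golden Rule}

Let $p_1=3$. For $j\ge2$ let $p_j$ be the root of $j\lambda(p)=1$, with $p_j=5$ if there is none. Then $\Gamma_j$ is analytic on $(p_{j-1},5)$, and $N=j$ on $(p_{j-1},p_j)$. We define
\[
\mathcal E=\{p_j:j\ge2,\ p_j<5\}\cup\bigcup_{j\ge2}\{p\in(p_{j-1},p_j):\Gamma_j(p)=0\}.
\]
By \eqref{lower} and the next proposition, $\mathcal E$ has no accumulation point in $[3,5)$.

\begin{proposition}\label{prop:FGR}
For every $j\ge2$ and $p'<5$, the function $\Gamma_j$ has finitely many zeros in $(p_{j-1},p')$.
\end{proposition}

\subsection{Three-wave interactions}

For $m_3=m_1+m_2$ let
\[
\cT(m_1,m_2;\nu)=\int\mathbf F''(E_{m_1},E_{m_2})\cdot E_{m_3}\,dx .
\]
Since $\mathbf F''=O(Q^{p-2})$, this is analytic near every point with $m_1,m_2\ge1$ and $\nu=1$. In this subsection we fix $m_1,m_2\ge1$ and take $\nu$ close to $1$.

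The integrands below consist, near $\pm\infty$, of finitely many terms $x^ne^{|x|+iKx}$ with $K\in\R$ and an exponentially decaying remainder. For such a function $\phi$, let $\fp\phi$ be the value at $\epsilon=0$ of the analytic continuation of $\int e^{-\epsilon|x|}\phi\,dx$. This finite part extends the ordinary integral and annihilates derivatives of such functions. It also commutes with Taylor expansion in $\nu$, since the exponents will not depend on $\nu$.

\begin{lemma}\label{lem:vertex}
Let $w_n$ be the first component of the solution of \eqref{ww} that corresponds to $E_{m_n}$. With $\sum$ denoting the cyclic sum,
\begin{equation}\label{vertex}
\cT=\fp Q^{-1}\Bigl(\sum w_1w_2L_3w_3+\nu(\nu-1)(2-\nu)\,q\,w_1w_2w_3\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $(\mu_1,\mu_2,\mu_3)=(m_1,m_2,-m_3)$. Let $(Q\alpha_n,Q\beta_n)$ be the solutions of \eqref{ab} that correspond to $E_{m_1}$, $E_{m_2}$ and $\sigma_1E_{m_3}$. With $\cD=-Q^{-2}\px Q^2\px$ and $\cD_+=\cD-2\nu W$, they satisfy
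\[
\cD\beta_n=\mu_n\alpha_n,\qquad\cD_+\alpha_n=\mu_n\beta_n .
\]
Since $\mathbf F=\sigma_1\nabla(fg)^{\nu+1}/(\nu+1)$, we have
\[
2\cT=\nu\int Q^2W\Bigl(p\,\alpha_1\alpha_2\alpha_3-\sum\alpha_1\beta_2\beta_3\Bigr).
\]

\emph{Step 1: Hydrodynamic form.} Integrals involving $\alpha_n,\beta_n$ are now understood as finite parts. Substitute $2\nu W\alpha_1=\cD\alpha_1-\mu_1\beta_1$ and move $\cD$ onto $\beta_2\beta_3$. Using $\mu_1+\mu_2+\mu_3=0$, we get
\begin{align*}
2\nu\sum\int Q^2W\alpha_1\beta_2\beta_3&=-\sum\int Q^2\bigl(\alpha_1\alpha_2\cD_+\alpha_3+2\alpha_1\beta_2'\beta_3'\bigr)\\
&=\int Q^2\Bigl(6\nu W\alpha_1\alpha_2\alpha_3-2\sum\alpha_1(\alpha_2'\alpha_3'+\beta_2'\beta_3')\Bigr).
\end{align*}
Put $\chi_n=\beta_n'/\mu_n$. Then $Q^2\alpha_n=-(Q^2\chi_n)'$ and $w_n=Q\chi_n'$. One more integration by parts gives
\begin{equation}\label{hydro}
2\cT=C(\alpha_1,\alpha_2,\alpha_3)-\sum\mu_1^2\int Q^2\chi_1'\chi_2\chi_3,
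\end{equation}
where $C(\alpha_1,\alpha_2,\alpha_3)=\int Q^2\bigl(\sum\alpha_1\alpha_2'\alpha_3'+2\nu(\nu-1)W\alpha_1\alpha_2\alpha_3\bigr)$.

\emph{Step 2: Lagrangian form.} Consider $I[\rho]=\int\frac{(\rho')^2}{4\rho}+\rho-\frac{\rho^{\nu+1}}{\nu+1}$. Its Taylor expansion at $Q^2$ is
\[
I[Q^2(1+\phi)]=I[Q^2]+\frac14\int Q^2\phi\,\cD_+\phi-\frac1{12}C(\phi,\phi,\phi)+\dots
\]
For small $\chi\in C_c^\infty$, let $\rho$ be the push-forward of $Q^2dx$ under $x\mapsto x+\chi(x)$. On the one hand, $\rho=Q^2-(Q^2\chi)'+\frac12(Q^2\chi^2)''+\dots$ On the other hand, changing variables and setting $J=(1+\chi')^{-1}$,
\[
I[\rho]=\int Q^2\Bigl(\frac14(J')^2+1+q\Bigl(\frac\nu2J^2-J^\nu\Bigr)\Bigr).
\]
We compare the cubic terms, using $L_3=L_-+2\nu(2-\nu)q$. With $Q^2\alpha=-(Q^2\chi)'$ and $w=Q\chi'$, this gives
\[
\frac1{12}C(\alpha,\alpha,\alpha)-\frac14\int Q^2\chi^2(\cD_+\alpha)''=\int Q^{-1}\Bigl(\frac12w^2L_3w+\frac{\nu(\nu-1)(2-\nu)}6qw^3\Bigr).
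\]
Now polarize this identity. Since it holds for all test functions, the two integrands differ by the derivative of a trilinear differential expression, whose coefficients are $Q^2$ times polynomials in $\tanh(\nu x)$. So it holds for $\chi_1,\chi_2,\chi_3$ in the sense of finite parts. As $(\cD_+\alpha_1)''=\mu_1^2\chi_1'$, the left side becomes $\cT$ by \eqref{hydro}. The right side becomes that of \eqref{vertex}.
\end{proof}

Write $w_n=f_n+g_n$ as in \eqref{fg}, and $m_n=1+k_n^2$. At $\nu=1$ the system \eqref{fg} is free, so $g_n=0$ and $f_n$ is a nonzero multiple of $\cos(k_nx)$. Multiplying $E_{m_n}$ by a nonvanishing analytic factor, we may assume $f_n(0)=1$ for $\nu$ near $1$.

\begin{lemma}\label{lem:expand}
With this normalization,
\[
\cT=-\frac{\pi(\nu-1)}{4\sqrt2\,m_3}\sum_\pm\frac{(k_3-k_1)(k_3-k_2)}{\cosh\bigl(\frac\pi2(k_1+k_2+k_3)\bigr)}+O\bigl((\nu-1)^2\bigr).
\]
The sum runs over the eight choices of the signs of $k_1,k_2,k_3$, and all its terms are positive.
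\end{lemma}

\begin{proof}
Let $\epsilon=\nu-1$. By \eqref{fg}, up to terms of order $\epsilon^2$,
\[
f_n=\cos(k_nx),\qquad g_n=\epsilon(-\px^2+1+m_n)^{-1}(qf_n).
\]
Since $L_3w_n=m_n(f_n-g_n)$ and $m_3=m_1+m_2$, Lemma~\ref{lem:vertex} gives
\[
\cT=\fp Q^{-1}\bigl((2m_3+\epsilon q)f_1f_2f_3+2m_2g_1f_2f_3+2m_1f_1g_2f_3\bigr)+O(\epsilon^2).
\]
We replace each $f_n$ by $e^{ik_nx}$ and average over the signs at the end. Let $K=k_1+k_2+k_3$ and $\Sigma=2^{-1/2}\pi\sech(\pi K/2)$. We compute to first order in $\epsilon$.

The term containing $q$ contributes $\epsilon\Sigma$. Since $(Q^{-1})''=(1+\epsilon q)Q^{-1}$, we have $\fp Q^{-1}e^{iKx}=-\epsilon\Sigma/(1+K^2)$. For the term with $g_1$, put $l=k_2+k_3\ne0$. We use
\[
\int\sech^2(x)e^{\pm x+iKx}dx=\pi(1\pm iK)\sech(\pi K/2),\qquad(l\mp i)^2+1+m_1=2l(k_3\mp i),
\]
where the second identity follows from $m_1=k_3^2-k_2^2$. Integration by parts yields
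\[
\fp Q^{-1}g_1e^{ilx}=\epsilon\Sigma\operatorname{Re}\frac{1+iK}{2l(k_3-i)}=-\frac{\epsilon\Sigma}{2m_3}\,\frac{k_1+k_2}{k_2+k_3}.
\]
The term with $g_2$ is symmetric. The total is $\epsilon\Sigma$ times
\[
1-\frac{2m_3}{1+K^2}-\frac{k_1+k_2}{m_3}\Bigl(\frac{m_2}{k_2+k_3}+\frac{m_1}{k_1+k_3}\Bigr).
\]
Let $P=(k_1+k_3)(k_2+k_3)$. From $k_3^2=1+k_1^2+k_2^2$ we get $1+K^2=2P$. The last display, multiplied by $m_3P$, equals
\[
m_3(k_1k_2-1)-(k_1+k_2)^2(1+k_1k_2)=-2m_1m_2=-2P(k_3-k_1)(k_3-k_2).
\]
This proves the formula. Its terms are positive because $|k_3|>|k_1|,|k_2|$.
\end{proof}

The identity $\cT(1,1;1)=0$ is the null structure for the radiation used in \cite{LL}. Lemma~\ref{lem:expand} shows that it is broken at first order in $p-3$, as are all its analogues at higher frequencies.

\subsection{Induction across the thresholds}

\begin{proof}[Proof of Proposition~\ref{prop:FGR}]
For $j\ge1$ let $S_j(p)=\cT(\lambda,j\lambda;\nu)$. The factor $E_\lambda$ decays at the rate $\sqrt{1-\lambda}$, and $p-2>1$. So by \eqref{Egrowth} the integral converges and is analytic on $(3,5)$. By \eqref{lower}, $\lambda=1+O((p-3)^2)$ as $p\downarrow3$. Lemma~\ref{lem:expand} then shows that $S_j(p)\ne0$ for small $p-3>0$. Hence the zeros of each $S_j$ have no accumulation point in $[3,5)$. Since $\Gamma_2=\frac12S_1$, the proposition holds for $j=2$.

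Let $j\ge2$ with $p_j<5$, and assume that $\Gamma_j\not\equiv0$. Since $\lambda'<0$, the relation $\kappa^2=1-j\lambda(p)$ defines $p$ as an even analytic function of $\kappa$ near $\kappa=0$. For small $\kappa$ of either sign, let $\Psi^\kappa$ be the even solution of
\[
\cM(j\lambda)\Psi^\kappa=G_j,\qquad\Psi^\kappa=\bigl(A(\kappa)e^{-\kappa x},0\bigr)+O(e^{-x/2})\quad(x\to+\infty).
\]
It exists, is unique, and is analytic in $\kappa$. Indeed, it is a particular solution of size $O(e^{-x/2})$ plus a combination of $D_{j\lambda}$ and a Jost solution $\sim(e^{-\kappa x},0)$, all of which are analytic in $\kappa$. The two coefficients are determined by $(\Psi^\kappa)'(0)=0$. This linear system is invertible at $\kappa=0$, because there is no threshold resonance.

For $\kappa>0$ we have $\Psi^\kappa=\Psi_j$. By \eqref{harm}, $G_{j+1}$ is the sum of $\mathbf F''(E_\lambda,\Psi_j)$ and of terms that involve only $\Psi_1,\dots,\Psi_{j-1}$. The latter are analytic in $p$ near $p_j$, hence even in $\kappa$. Thus $\Gamma_{j+1}$ extends to an analytic function $\widetilde\Gamma(\kappa)$ near $\kappa=0$.

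The difference $\Psi^\kappa-\Psi^{-\kappa}$ is an even homogeneous solution without the fastest growing mode. So it equals $d(\kappa)E_{j\lambda}$ for some number $d(\kappa)$, and
\[
\widetilde\Gamma(\kappa)-\widetilde\Gamma(-\kappa)=d(\kappa)S_j(p).
\]
For small $\kappa>0$ we have $S_j(p)\ne0$ and $\Gamma_j(p)\ne0$. The latter forces $A(\kappa)\ne0$, since otherwise $\Gamma_j=\int\cM(j\lambda)\Psi^\kappa\cdot E_{j\lambda}$ would vanish by integration by parts. As $e^{\kappa x}$ and $e^{-\kappa x}$ are independent, it follows that $d(\kappa)\ne0$. So $\widetilde\Gamma\not\equiv0$. Consequently $\Gamma_{j+1}\not\equiv0$, and its zeros do not accumulate at $p_j$.
\end{proof}

\section{Bootstrap Setup and Proof of Theorem~\ref{thm}}

Fix $p\notin\mathcal E$. It suffices to prove the theorem for $s$ close to $\frac1{2N-2}$. On $[0,T]$ we use the norm $\mathsf L=\|\jap t^sh\|_{L^2([0,T])}$ and a norm $\mathsf X$ that depends on $N$.

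\smallskip
\noindent\emph{Case I: $N=2$.} Let $\delta>0$ be small, with $130p\delta<\nu-1$, and set
\[
s=\tfrac12-\delta,\qquad s'=\tfrac12+11\delta,\qquad\mathsf X=\sup_{0\le t\le T}\jap t^{-130\delta}\|u(t)\|_{s',t}.
\]
Since $L^{2,s'}\subset L^1$, the dispersive estimate and \eqref{orb} give
\begin{equation}\label{dispI}
\|u(t)\|_{L^\infty}\lesssim(\eps+\mathsf X)\jap t^{-\frac12+130\delta}.
\end{equation}

\noindent\emph{Case II: $N\ge3$ and even data.} By \eqref{window} we may take $s_c<s<\frac1{2N-2}$. Set
\[
s'=s,\qquad\mathsf X=\sup_{0\le t\le T}\|u(t)\|_{s,t}+\|u\|_{L^{p-1}([0,T];L^\infty)}.
\]

In both cases \eqref{chain} implies
\begin{equation}\label{A}
\|u(0)\|_{L^{2,1}}+\int_0^T\|F(u)\|_{s',t}\,dt\lesssim\mathsf A:=\eps+\mathsf X^p .
\end{equation}
We fix $\theta\in(0,1)$ so small that $\beta=(1-\theta)/N$ satisfies $2s<\beta/(1-\beta)$.

\begin{proposition}[Control of the internal mode]\label{prop:A}
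If $\eps$ and $\mathsf L$ are sufficiently small, then
$\sup_{[0,T]}\jap t^s|z|+\mathsf L\lesssim\eps^\theta+\mathsf A$.
In Case II we also have $\|u\|_\cY\lesssim\mathsf L+\mathsf A$.
\end{proposition}

\begin{proposition}[Radiation bounds]\label{prop:B}
If $\eps$ and $\mathsf L$ are sufficiently small, then $\mathsf X\lesssim\mathsf L+\mathsf A$.
\end{proposition}

These are proved in the last two sections.

\begin{proof}[Proof of Theorem~\ref{thm}]
The quantity $\mathsf L+\mathsf X$ is continuous in $T$ and is $O(\eps)$ at $T=0$. While it is small, the two propositions bound it by $C(\eps^\theta+\mathsf X^p)$. Hence
\[
\sup_{t\ge0}\jap t^s|z|+\mathsf L+\mathsf X\lesssim\eps^\theta\qquad\text{with }T=\infty .
\]
By \eqref{mod}, $v$ and $\mathsf M(\Phi)$ converge at the rate $\eps^{2\theta}\jap t^{-2s}$. So does $\omega$, because $\mathsf M(\Phi)=\mathsf M(Q_\omega)+O(|z|^2)$ and $\partial_\omega\mathsf M(Q_\omega)>0$. Since $\|r-u\|_{H^1}\lesssim|z|$, it remains to prove decay and scattering for $u$.

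In Case I the decay follows from \eqref{dispI}, as $\delta$ is arbitrary. We have $F(u)\in L^1_tL^2_x$, and $\cG\in L^{4/3}_tL^1_x$ because $s>\frac14$. So $e^{-it\px^2}u(t)$ converges in $L^2$ by \eqref{ueq} and the Strichartz estimates.

In Case II, Sobolev embedding gives $\|u(t)\|_{L^{2/(1-2s)}}\lesssim t^{-s}\|u(t)\|_{s,t}$. The Gagliardo--Nirenberg inequality and \eqref{orb} then give the asserted $L^\infty$ decay. By \eqref{duhH} below, \eqref{H1} and \eqref{H3}, the function $e^{itH}u(t)$ converges in $L^2$ to some $u_*$. Finally, $e^{-itH}u_*(x)=(e^{it\px^2}\mathcal Ju_*)(|x|)$ is asymptotic in $L^2$ to the free wave with $\hat u_+(\xi)=\widehat{\mathcal Ju_*}(|\xi|)$.

In both cases $u_+\in H^1$ by \eqref{orb}.
\end{proof}

\section{Control of the Internal Mode}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
Here $o(1)$ refers to the limit $\eps+\mathsf L\to0$. We write $[f]=\|\jap t^s\|f\|_\loc\|_{L^2([0,T])}$.

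\emph{Step 1: Freezing the center.}
Let $\zeta$ solve \eqref{ueq} with the localized source placed at the origin:
\[
i\partial_t\zeta+\px^2\zeta=-F(u)+e^{i\gamma}\cG(t,x),\qquad\zeta(0)=u(0).
\]
We claim that, in a suitable Galilean frame,
\begin{equation}\label{freeze}
[u(t,\cdot+X)-\zeta]\lesssim\mathsf A+o(1)\mathsf L .
\end{equation}
In Case II we have $\zeta=u$. In Case I, note that $\eta$, $z$, $\mathsf L$ and $\mathsf X$ are Galilei invariant. We may therefore apply a boost of size $O(\eps)$ and assume $v(T)=0$. Then \eqref{mod} gives $|v(t)|\lesssim\mathsf L^2\jap t^{-1+2\delta}$, and hence
\begin{equation}\label{drift}
|X(t)-X(t')|\lesssim(\eps+\mathsf L^2)\min\bigl(|t-t'|,|t-t'|^{2\delta}\bigr),\qquad|X(t)|\lesssim\jap t^{2\delta}.
\end{equation}

We compare the free Duhamel formulas for $u(t,\cdot+X)$ and $\zeta$. In the terms with $\cG$, the two kernels differ by at most
\[
C|t-t'|^{-\frac32}|\Delta|\bigl(|\Delta|+|y|+|y'|\bigr),\qquad\Delta=X(t)-X(t').
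\]
By \eqref{drift}, this is at most $o(1)\jap y\jap{y'}$ times a decreasing integrable function of $|t-t'|$. Convolution with such a function is dominated by the maximal function, and $\jap t^{2s}$ is an $A_2$ weight. So these terms contribute $o(1)\mathsf L$.

For the remaining terms, by \eqref{A} and Minkowski's inequality, it suffices to show that every free wave $\phi=e^{it\px^2}f$ satisfies $[\phi(t,\cdot+X)-\phi]\lesssim\|f\|_{L^{2,s'}}$. Let $\tilde\phi=\phi(t,x)-\phi(t,0)$. Its Fourier transform in time, at $\tau=\xi^2$ with $\xi>0$, is a constant multiple of
\[
\frac{e^{ix\xi}-1}\xi\hat f(\xi)+\frac{e^{-ix\xi}-1}\xi\hat f(-\xi).
\]
This expression is odd in $\xi$. Lemma~\ref{lem:sob}(i) with $r=s'$ and $r'=\frac12+5\delta=s+6\delta$ therefore gives
\[
\|\jap t^{s+6\delta}\tilde\phi(\cdot,x)\|_{L^2_t}\lesssim\jap x^2\|f\|_{L^{2,s'}}.
\]
Since $\|\phi(t,\cdot+X)-\phi(t)\|_\loc\lesssim\jap X^3\|\jap x^{-3}\tilde\phi(t)\|_{L^2}$, we obtain \eqref{freeze}.

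\emph{Step 2: The radiation near the solitary wave.}
Let $\eta_0=e^{-i\gamma}\zeta$, and define $g$ by $\cG=-F'(Q)\eta_0-g$. We have
\[
|F(\Phi+\eta)-F(\Phi)-F(\eta)-F'(Q)\eta|\lesssim\eps e^{-3c|y|}|\eta| .
\]
Together with \eqref{res}, \eqref{mod}, \eqref{freeze} and the orthogonality conditions, this gives
\[
\|\vec g-z^NG-\bar z^N\sigma_1G\|_{\cY^*}+\|P_d\vec\eta_0\|_\cY\lesssim\mathsf A+o(1)\mathsf L .
\]
We apply Proposition~\ref{prop:lin}. In Case II this yields in particular $\|u\|_\cY\lesssim\mathsf L+\mathsf A$.

Write $R(\tau)=R(N\lambda)+(\tau-N\lambda)R_1(\tau)$. Since $N\lambda>1$, the multiplier $\mathbf R_1$ is causal and $\jap\tau R_1$ is bounded in $C^{1/2}$. In particular $R_1\in H^s_\tau$. On $t<T$ we have
\[
(i\partial_t-N\lambda)(1_{t>0}z^N)=iz(0)^N\delta_0(t)+O(\eps h).
\]
Thus $\mathbf R(z^N\sigma_3G)=z^N\Psi+O_\cY(\eps+\eps\mathsf L)$, where $\Psi=R(N\lambda)\sigma_3G$. The term with $\bar z^N$ is obtained by conjugation. We conclude that
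\begin{equation}\label{slave}
\bigl[e^{ivy}\eta-z^N\Psi^1-\bar z^N\overline{\Psi^2}\bigr]\lesssim\mathsf A+o(1)\mathsf L .
\end{equation}
In particular $\mathsf L\lesssim\mathsf Z+\mathsf A$, where $\mathsf Z=\|\jap t^sz^N\|_{L^2([0,T])}$.

\emph{Step 3: Damping.}
Since $P_d\sigma_3G=0$, the function $\Psi$ is an even solution of $\cM(N\lambda)\Psi=G$. At infinity it behaves like $(Ae^{ik|x|},0)$, with $k=\sqrt{N\lambda-1}$. Integration by parts gives
\[
\operatorname{Im}\int G\cdot\Psi=2k|A|^2 .
\]
It also shows that $A=0$ would imply $\Gamma_N=\int G\cdot E_{N\lambda}=0$. As $p\notin\mathcal E$, the number $\Gamma=2N\lambda k|A|^2$ is positive. Inserting \eqref{res} and \eqref{slave} into \eqref{Ddot}, we find for some constant $C_1$ that
\[
\frac d{dt}\mathsf D=-\Gamma|z|^{2N}+\operatorname{Re}(C_1z^{2N})+\varrho,\qquad\int_0^T\jap t^{2s}|\varrho|\,dt\lesssim\mathsf L\bigl(\mathsf A+o(1)\mathsf L\bigr).
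\]
We have $\frac d{dt}z^{2N}=-2iN\lambda z^{2N}+O(\eps h^2)$. So the oscillating term is removed by adding a term of size $O(|z|^{2N})$ to $\mathsf D$. Multiply by $\jap t^{2s}$, integrate, and use $\mathsf L\lesssim\mathsf Z+\mathsf A$. This yields
\[
\sup_{[0,T]}\jap t^{2s}|z|^2+\mathsf Z^2\lesssim\mathsf A^2+\int_0^T\jap t^{2s-1}|z|^2\,dt .
\]
By \eqref{orb}, $|z|^2\lesssim\eps^{2\theta}|z|^{2N\beta}$. H\"older's inequality bounds the last integral by
\[
C\eps^{2\theta}\mathsf Z^{2\beta}\Bigl(\int_0^\infty\jap t^{2s-\frac1{1-\beta}}\,dt\Bigr)^{1-\beta}\lesssim\eps^{2\theta}\mathsf Z^{2\beta},
\]
where the integral converges by the choice of $\theta$. Young's inequality finishes the proof.
\end{proof}

\section{Weighted Estimates for the Radiation}

\begin{proof}[Proof of Proposition~\ref{prop:B}]
In Case II we write \eqref{ueq} as
\begin{equation}\label{duhH}
i\partial_tu-Hu=-F(u)+g,\qquad g=e^{i\gamma}\cG-2u(t,0)\delta_0 .
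\end{equation}
By \eqref{mod} and Proposition~\ref{prop:A}, $\|g\|_{\cY^*}\lesssim\mathsf L+\mathsf A$. Since $s>s_c$, Lemma~\ref{lem:H} applies with $\ell=p-1$. The initial data and $F(u)$ contribute $O(\mathsf A)$ to $\mathsf X$, by \eqref{H1}, \eqref{H2} and \eqref{A}. The contribution of $g$ to $\sup_t\|u\|_{s,t}$ is bounded by \eqref{H1} and \eqref{H3}. Moreover, \eqref{H2} and \eqref{H3} show that $g\mapsto\int_0^Te^{-i(t-t')H}g(t')\,dt'$ maps $\cY^*$ to $L^{p-1}_tL^\infty_x$. Since $p-1>2$, the Christ--Kiselev lemma \cite{CK} allows us to restrict the integral to $t'<t$. This settles Case II.

In Case I we work in the frame of \eqref{drift}. The source $g=e^{i\gamma}\cG(t,\cdot-X)$ satisfies
\[
\|\jap x^2g(t)\|_{L^2}\lesssim\jap t^{4\delta}h(t),\qquad\|g(t)\|_{H^1}\lesssim\eps .
\]
By \eqref{A}, it suffices to show for $t\le T$ that
\[
\Xi(\xi)=\int_0^te^{it'\xi^2}\hat g(t',\xi)\,dt'\qquad\text{satisfies}\qquad\|\Xi\|_{H^{s'}}\lesssim\jap t^{130\delta}(\mathsf L+\eps).
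\]
The part $|\xi|\gtrsim\jap t^{10}$ has $L^2$ norm $O(\eps\jap t^{-9})$ and $H^1$ norm $O(\eps\jap t^2)$. So it is $O(\eps)$ in $H^{s'}$.

We split the rest into dyadic blocks $\jap{t'}\sim M$ and $|\xi|\sim K$, where $M^{-1/2}\le K\lesssim\jap t^{10}$. The lowest block includes all $|\xi|\lesssim M^{-1/2}$. Use Plancherel's theorem in $\tau=\xi^2$, or the Cauchy--Schwarz inequality on the lowest block. Each block then has $L^2$ norm at most
\[
CK^{-\frac12}\|g\|_{L^1_xL^2(\jap{t'}\sim M)}\lesssim K^{-\frac12}M^{4\delta-s}\mathsf L .
\]
A derivative in $\xi$ costs a factor $O(MK)$. By interpolation, the $H^{s'}$ norm of the block is at most
\[
C(MK)^{s'}K^{-\frac12}M^{4\delta-s}\mathsf L=CK^{11\delta}M^{16\delta}\mathsf L\lesssim\jap t^{126\delta}\mathsf L .
\]
There are $O(\log^2(2+t))$ blocks, and the proposition follows.
\end{proof}

\end{document}
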